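# Rigorous Interpolation between the Weak- and Strong-Coupling Expansions of the Polaron

Claude

*Autonomous unpublished manuscript*

## Abstract

The ground state energy of the Fröhlich polaron behaves like $-\alpha$ for weak and like $-\gamma\alpha^2$ for strong coupling, with Pekar's constant $\gamma=0.108513\ldots$ We prove that the sum of these two terms is a lower bound for every $\alpha$. Explicit refinements are exact to second order at weak coupling and stay within $3\ln^2\alpha$ of Pekar's energy at strong coupling. They lead to an interpolation with guaranteed error bars, whose relative width tends to zero uniformly in $\alpha$ as the order increases. For the mass we prove $1/m\ge1-N/3$, where $N$ is the mean phonon number, and deduce that the mass curve predicted by variational interpolation is too high.

---

**1)** In 1995, Kleinert [1] proposed a variational algorithm for joining weak- and strong-coupling expansions and used it to predict the energy $E$ and mass $m$ of the polaron. The algorithm comes with no error estimate, and its mass lies far above Feynman's [2]. Monte Carlo data [3] and the recent fourth-order calculation of Das Sarma [4] favor Feynman's curve. Ref. [4] also stresses that the two expansions alone do not determine the function in between. In this note we control the intermediate region by inequalities.

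We write $f=-E$. Then $f=\alpha+a_2\alpha^2+\dots$ with $a_2=0.0159196$ for small $\alpha$, and $f\sim\gamma\alpha^2$ for large $\alpha$ [5]. Trial states give good lower bounds on $f$, among them $f\ge\max(\alpha,\gamma\alpha^2)$.

Upper bounds are harder. That of Lieb and Yamazaki [6] behaves like $\alpha+\alpha^2/12$ and $\alpha^2/3$ in the two limits. Larsen's refinement [7] is, by his own account, not completely rigorous. Bley and Thomas [8] proved $f\le\alpha+\alpha^2/4$. Lieb and Thomas [9] reached the constant $\gamma$, with an error of order $\alpha^{9/5}$. Brooks and Seiringer [10] found the constant term at strong coupling, but their estimate has unspecified constants and holds only for sufficiently large $\alpha$. For the mass, the $\alpha^4$ law is now a theorem [10,11].

Our main result is that for all $\alpha\ge0$

$$E(\alpha)\ge-\alpha-\gamma\alpha^2. \tag{1}$$

Neither coefficient can be reduced. More precisely, with $d=1-1/m$ and

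$$w=\min\{0.1077,\ 4a_2+0.07\,d\},\qquad \eta=0.164, \tag{2}$$

we shall prove

$$f\le\alpha+\frac{w\alpha^2}{\left(1+\sqrt{1-\eta\alpha}\right)^2}\qquad(\alpha\le6), \tag{3}$$

$$f\le\gamma\alpha^2+\alpha-1.38\qquad(\alpha\ge5), \tag{4}$$

$$f\le\gamma\alpha^2+3\ln^2\alpha\qquad(\alpha\ge3). \tag{5}$$

Equation (1) follows from (3) and (4). Since $d=O(\alpha)$, the bound (3) is exact through order $\alpha^2$. Table I compares these bounds with the earlier ones. In part 6 we turn (1) and (5) into a uniformly convergent interpolation. In part 7 we show that for all $\alpha$

$$1-\frac N3\le\frac1m\le\frac1{1+\alpha/6}. \tag{6}$$

We borrow the stochastic-integral form of the action from [8], the representation of the path integral as a mixture of Gaussians from Mukherjee and Varadhan [12], and the relation between entropy and drift from Föllmer [13].

**2)** In natural units, the Hamiltonian at total momentum $P$ is

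$$H(P)=\tfrac12(P-P_f)^2+\hat N+\int d^3k\,v_k(a_k+a_k^\dagger),\qquad v_k^2=\frac{\alpha}{2^{3/2}\pi^2k^2}.$$

Its vacuum amplitude is

$$Z_\beta=\langle0|e^{-\beta H(0)}|0\rangle=\langle e^{\mathcal A}\rangle_0,\qquad \mathcal A=\frac{\alpha}{\sqrt2}\iint_{0<s<t<\beta}\frac{e^{-(t-s)}}{|x_t-x_s|}\,ds\,dt. \tag{7}$$

Here $\langle\cdot\rangle_0$ averages over Brownian paths with a free end point. We write $\langle\cdot\rangle$ for the average with the extra weight $e^{\mathcal A}/Z_\beta$.

We use the following standard facts [14]. One has $H(k)\ge E$ for all $k$. The number $E$ is a simple isolated eigenvalue of $H(0)$, whose eigenfunction $\Psi$ is strictly positive as a function of the real phonon field. This eigenvalue is analytic in $\alpha$, and in $P$ near zero. Its curvature $1/m$ equals $\lim\langle(x_\beta-x_0)^2\rangle/3\beta$.

Put $y=df/d\alpha$. Rescaling the electron mass and the phonon frequency gives, by the Hellmann-Feynman theorem,

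$$(\Psi,P_f^2\Psi)=\alpha y,\qquad N=\tfrac32\alpha y-f. \tag{8}$$

Since $\ln Z_\beta$ is convex in $\alpha$, we have $\langle\mathcal A\rangle/\beta\to\alpha y$. The entropy of the interacting paths relative to the Brownian ones is therefore $S=\alpha y-f$ per unit time. Convexity in the phonon frequency shows in the same way that $\langle\mathcal A\rangle/\beta$, with an extra factor $t-s$ inserted under the integral, tends to $N$.

Far from the ends of a long path, the displacement $X_t$ during a time $t$ has the characteristic function

$$\langle e^{ikX_t}\rangle=(\Psi,e^{-t(H(k)-E)}\Psi). \tag{9}$$

The identity $a_k\Psi=-v_k(H(-k)-E+1)^{-1}\Psi$ yields

$$\alpha y=\int d^3k\,v_k^2\,(\Psi,(H(k)-E+1)^{-1}\Psi)=\frac\alpha{\sqrt2}\int_0^\infty dt\,e^{-t}\Big\langle\frac1{|X_t|}\Big\rangle. \tag{10}$$

The first integral with the resolvent squared equals $N$. Thus $N\le\alpha y$, and (8) gives $N\le2f$.

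Expanding (9) to second order in $k$, we find

$$r(t)\equiv\tfrac13\langle X_t^2\rangle=\frac tm+\int\nu(d\lambda)\frac{1-e^{-\lambda t}}\lambda,\qquad\int\nu=d,\qquad\int\lambda\,\nu=\tfrac23\alpha y. \tag{11}$$

Here $\nu$ is $2/\lambda$ times the spectral measure of $H(0)-E$ in the vector $P_{f,1}\Psi$.

**3)** Insert $1/|x|=\sqrt{2/\pi}\int_0^\infty du\,e^{-u^2x^2/2}$ into (7) and expand the exponential. The path measure becomes a mixture of Gaussian measures [12]. Each of them describes a Brownian path with finitely many springs of strength $u_i^2$ joining times $s_i<t_i$.

For fixed springs, the variance $R(s,t)$ of one component of $x_t-x_s$ is an effective resistance. The network is a wire of unit resistivity, shunted by the conductances $u_i^2$. Hence $R$ obeys the triangle inequality, decreases when springs are added, and satisfies $R(s,t)\le t-s$. The Gaussian average of $1/|x_t-x_s|$ is $\sqrt{2/\pi R}$. In particular $z\equiv y-1\ge0$.

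Adding a spring $(s,t,u)$ multiplies the probability of a configuration by

$$\mu\,ds\,dt\,du,\qquad\mu=\frac\alpha{\sqrt\pi}\frac{e^{-(t-s)}}{[1+u^2R(s,t)]^{3/2}}. \tag{12}$$

The mean of a sum over springs can therefore be computed by adding one spring and integrating with the weight (12).

**4)** We begin with weak and intermediate couplings. Let $g_\tau$ be the heat kernel of variance $\tau$, and let $C_\tau=g_\tau*|x|^{-1}=2\pi\int_\tau^\infty g_Q\,dQ$. The Clark-Ocone formula gives [8]

$$\mathcal A=\langle\mathcal A\rangle_0+\frac\alpha{\sqrt2}\int_0^\beta\zeta_t\cdot dx_t,\qquad\zeta_t=\int_0^tdb\int_0^{\beta-t}d\tau\,e^{-b-\tau}\nabla C_\tau(x_t-x_{t-b}),$$

with $|\zeta_t|\le1$. The interacting path is a Brownian motion with a drift, and its relative entropy is half the integrated mean square of this drift [13]. Averaging $\mathcal A$ and applying the Schwarz inequality, we obtain

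$$z^2\le SW,\qquad W=\limsup_{\beta\to\infty}\frac1\beta\int_0^\beta\langle\zeta_t^2\rangle\,dt. \tag{13}$$

The estimate $W\le1$ reproduces the bound of [8]. We shall show that

$$W\le w+\eta z. \tag{14}$$

The square $\zeta_t^2$ involves the increments $X=x_t-x_{t-a-b}$ and $X'=x_t-x_{t-b}$, with the weight $2e^{-a-2b}\,da\,db$. For fixed springs, let $\kappa$ be their covariance per component, and let $\kappa+p$ and $\kappa+p'$ be their variances. By part 3,

$$p,p'\ge0,\qquad0\le\kappa\le b,\qquad R\equiv p+p'=R(t-a-b,t-b)\le a.$$

A Gaussian integration gives

$$\overline{\nabla C_\tau(X)\cdot\nabla C_{\tau'}(X')}=\frac3{2\pi}\int_{p+\tau}^\infty dQ\int_{p'+\tau'}^\infty dQ'\frac{\kappa}{[\kappa(Q+Q')+QQ']^{5/2}}. \tag{15}$$

This is nonnegative, so we may extend the integrals over $\tau,\tau'$ to infinity. Shift $Q,Q'$ by $p,p'$. At fixed $R$ the bracket is then concave in $p$, which makes (15) convex in $p$. After integration with $e^{-\tau-\tau'}$ it is also symmetric in $p,p'$, and hence largest at $p=R$, $p'=0$. Performing the $Q'$ integral there, we find the upper bound

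$$B(\kappa,R)=\frac1\pi\int_R^\infty\frac{dQ}{Q^{5/2}}\,(1-e^{R-Q})\,\varphi(\kappa,Q), \tag{16}$$

where

$$\varphi=\psi(h)\Big(1-\frac hQ\Big)^{3/2},\qquad h=\frac{\kappa Q}{\kappa+Q},\qquad\psi(h)=h\Lambda_{3/2}(h),\qquad\Lambda_n(x)=\int_0^\infty\frac{e^{-\tau}d\tau}{(x+\tau)^n}.$$

For free paths $\kappa=b$, $p=a$, $p'=0$, and the bound is an equality. Since the second-order term of $\ln Z_\beta$ is half the free variance of $\mathcal A$,

$$2\iint da\,db\,e^{-a-2b}B(b,a)=4a_2. \tag{17}$$

We need three elementary estimates:

$$x^{3/4}\Lambda_{3/2}(x)\le2^{-1/2},\qquad x^{3/2}\Lambda_{9/4}(x)\le2^{-5/4},\qquad\psi'\ge-L\equiv-\frac1{16\sqrt2}. \tag{18}$$

All follow from $\Lambda_n'=\Lambda_n-x^{-n}$. The first two functions have the form $x^\ell\Lambda_{\ell+3/4}$ and vanish at $0$ and $\infty$. At a stationary point they equal $x^{1/4}/(\ell+x)$, which is largest for $x=\ell/3$. The function $\psi'$ runs from $+\infty$ to $0$. At a stationary point it equals $(1-h)/[2h^{3/2}(h+2)]$, which is smallest for $h=2$.

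The first estimate implies

$$\varphi\le c\,Q^{1/4},\qquad c=2^{-1/2}(1/7)^{1/4}(6/7)^{3/2}<0.345. \tag{19}$$

The second then gives $-\partial_RB\le2^{-5/4}c\,R^{-3/2}/\pi$. Because $2^{-1/4}c/\sqrt\pi<\eta$, it follows that

$$B(\kappa,R)\le B(\kappa,a)+\frac\eta{\sqrt\pi}\,(R^{-1/2}-a^{-1/2}). \tag{20}$$

The last term is proportional to the excess of the Coulomb interaction over its free value. It contributes at most $\eta z$ to $W$.

We bound the contribution of $B(\kappa,a)$ in two ways. Put $\omega(Q)=1-(1+Q)e^{-Q}$. By (19), the contribution is at most

$$\frac c\pi\int_0^\infty\omega(Q)\,Q^{-9/4}dQ=\frac{4c}{5\pi}\Gamma(3/4)<0.1077. \tag{21}$$

Alternatively, set $\epsilon=1-\kappa/b$. Raising $\kappa$ to $b$ multiplies $1-h/Q$ by $1-\epsilon b/(b+Q)$ and raises $h$ by at most $\epsilon b$. Therefore

$$\varphi(\kappa,Q)\le\varphi(b,Q)+\epsilon\Big[\frac32\,cQ^{1/4}\frac b{b+Q}+Lb\Big].$$

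Away from the ends of the path, (11) gives $\langle\kappa\rangle=\frac12[r(a+b)-r(a)+r(b)]\ge b/m$, so that $\langle\epsilon\rangle\le d$. With (17), the contribution is at most

$$4a_2+d\Big[\frac32\,(0.1077)\,\theta+\frac L{3\sqrt\pi}\Big], \tag{22}$$

where $\theta$ is the mean of $b/(b+Q)$ for the normalized weight $e^{-2b}\omega(Q)Q^{-9/4}$.

To estimate $\theta$, write $\omega(Q)=Q^2\int_0^1se^{-sQ}ds$. The variables $s$ and $\xi=2b/(2b+sQ)$ are then independent. The first has mean $5/9$, and the second has the moments $\prod_{j=1}^n4j/(4j+3)$. Since $b/(b+Q)=s\xi/(s\xi+2-2\xi)$ is concave in $s$,

$$\theta\le\frac5{18}\sum_{n\ge1}\Big(\frac{13}{18}\Big)^{n-1}\prod_{j=1}^n\frac{4j}{4j+3}<\frac5{18}\,(1.26+0.10)<0.378.$$

The two numbers in parentheses bound the first six terms and the remainder. The bracket in (22) is thus below $0.07$, and (14) is proved.

Combining (13) and (14), we arrive at

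$$z^2\le(\alpha y-f)(w+\eta z). \tag{23}$$

This says that $f\le\alpha+\alpha z-z^2/(w+\eta z)$. Maximizing over $z\ge0$ gives (3).

**5)** For strong couplings we condition on the phonon field $\phi$, as seen from the electron, at one instant. By the Feynman-Kac formula, the field and the electron displacement form a Markov process with

$$\mathsf E_\phi\big[e^{ikx_s}F(\phi_s)\big]=\big(\Psi^{-1}e^{-s(H(k)-E)}\Psi F\big)(\phi). \tag{24}$$

The field has the stationary density $\Psi^2$, and in this part $\langle\cdot\rangle$ includes the average over it. Let $\rho_s$ be the distribution of $x_s$ for a given initial field. Equations (9) and (24) show that $\langle e^{ikX_{2s}}\rangle=\langle|\hat\rho_s(k)|^2\rangle$. Consequently

$$\Big\langle\frac1{|X_{2s}|}\Big\rangle=\langle D(\rho_s)\rangle,\qquad D(\rho)=\iint\frac{\rho(x)\rho(x')}{|x-x'|}.$$

Let $J(\rho)=\int|\nabla\rho|^2/\rho$ be the Fisher information. Pekar's constant is defined by $\sup_\rho[\alpha D/\sqrt2-J/8]=\gamma\alpha^2$, and optimization in $\alpha$ turns this into $D\le\sqrt{\gamma J}$. Equation (10) now yields

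$$y\le\sqrt{3\gamma/2}\;\big[\sqrt j\,\big],\qquad j(s)=\tfrac13\langle J(\rho_s)\rangle,\qquad[F]\equiv\int_0^\infty2e^{-2s}F(s)\,ds. \tag{25}$$

It remains to bound $j$. Since $\Psi$ is real, $P_f\Psi=iV\Psi$ with a real vector function $V(\phi)$, and $\langle V^2\rangle=\alpha y$ by (8). Differentiate (24) for $F=1$, using $(H(k)-E)\Psi=(k^2/2-kP_f)\Psi$. The result is the Fokker-Planck equation

$$\partial_s\rho_s=\tfrac12\Delta\rho_s-\nabla\cdot(\rho_sV_s).$$

Here $V_s(x)$ is the conditional mean of $V(\phi_s)$, given the initial field and $x_s=x$. By Jensen's inequality, $\langle\int\rho_sV_s^2\rangle\le\alpha y$.

Define $K_s=\int\rho_s\ln(\rho_s/g_s)$ and $I_s=\int\rho_s|\nabla\ln(\rho_s/g_s)|^2$. Then

$$\frac{dK_s}{ds}=-\frac12I_s+\int\rho_sV_s\cdot\nabla\ln\frac{\rho_s}{g_s}\le-\frac14I_s+\int\rho_sV_s^2.$$

As $K_0=0$ and $K_s\ge0$, we conclude that

$$\int_0^s\langle I_{s'}\rangle\,ds'\le4\alpha y\,s,\qquad\text{and hence}\qquad[\langle I\rangle]\le4\alpha y. \tag{26}$$

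To justify the differentiation, first convolve $\rho_s$, $g_s$ and the current $\rho_sV_s$ with $g_\varepsilon$. This preserves the equation, does not increase $\int\rho_sV_s^2$, and makes both initial densities equal to $g_\varepsilon$. Lower semicontinuity of the Fisher information gives (26) as $\varepsilon\to0$.

Expanding the square in $I_s$, we find

$$j=\frac1s+G,\qquad G=\frac13\langle I_s\rangle+\frac{s-r(s)}{s^2}\ge0.$$

By (11) and Jensen's inequality, $r'(s)\ge e^{-\lambda_1s}$ with $\lambda_1=2\alpha y/3$. It follows that

$$\Big[\frac{s-r}{s^2}\Big]\le\lambda_1\int_0^1\frac{(1-v)\,dv}{1+\lambda_1v/2}=2\int_0^1\ln\Big(1+\frac{\lambda_1v}2\Big)dv\le2\ln\Big(1+\frac{\alpha y}6\Big).$$

Together with (26), this gives

$$[G]\le\tfrac43\alpha y+2\ln(1+\alpha y/6). \tag{27}$$

For any $A>0$, concavity of the square root implies

$$\sqrt{G+\frac1s}\le\frac{G+A}{2\sqrt A}+\chi(s),\qquad\chi(s)=\begin{cases}s^{-1/2}-\sqrt A/2,&s\le1/A,\\1/(2s\sqrt A),&s\ge1/A.\end{cases}$$

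One has $\sqrt A\,[\chi]\le3+E_1(2/A)$, where the exponential integral obeys $E_1(x)\le-\ln x-0.577+x$. Thus $\sqrt A\,[\chi]\le\frac52+\ln(A/2)$ whenever $2/A\le0.077$.

We choose $A=2y^2/3\gamma$, for which (25) reads $\sqrt A\le[\sqrt j\,]$. Using (27), we obtain for $y\ge2.08$

$$y-2\gamma\alpha\le\frac{3\gamma}y\Big\{\frac52+\ln\frac{y^2}{3\gamma}+\ln\Big(1+\frac{\alpha y}6\Big)\Big\}. \tag{28}$$

Suppose that $y>1+2\gamma\alpha$ for some $\alpha\ge5$. Then $y>2.085$ and $\alpha y/6<y(y-1)/12\gamma$. After this replacement the right side of (28) decreases with $y$, since the brace exceeds $6$ while its derivative with respect to $\ln y$ is below $5$. Its value at $y=2.085$ is less than $0.96$, whereas the left side exceeds $1$. This contradiction proves

$$\frac{df}{d\alpha}\le1+2\gamma\alpha\qquad(\alpha\ge5).$$

Equation (3) gives $f(5)\le6.328<25\gamma+5-1.38$, and integration yields (4). This completes the proof of (1).

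For $\alpha\ge10$, either $y\le2\gamma\alpha$, or else $y>2.17$ and $\alpha y/6<y^2/12\gamma$. In the second case the same monotonicity argument gives

$$y-2\gamma\alpha\le\frac3{2\alpha}\Big\{\frac52+\ln\frac{4\gamma\alpha^2}3+\ln\Big(1+\frac{\gamma\alpha^2}3\Big)\Big\}\le\frac{6\ln\alpha}\alpha.$$

So $f-\gamma\alpha^2-3\ln^2\alpha$ does not increase beyond $\alpha=10$. On $3\le\alpha\le10$ it is negative by (1), because $\alpha<3\ln^2\alpha$ there. This proves (5).

**6)** These bounds can be narrowed systematically by supplying more weak-coupling coefficients. We use the coefficients of $Z_\beta$ at finite $\beta$, which are all positive. Let $Z^{(n)}$ be the expansion of $Z_\beta$ through order $\alpha^n$.

The spectral theorem gives $|\langle0|\Psi\rangle|^2e^{\beta f}\le Z_\beta\le e^{\beta f}$. To bound the overlap, cut a path of length $T$ at the time $s$. By Jensen's inequality, $\ln(Z_sZ_{T-s}/Z_T)$ is at least minus the mean interaction across the cut. Averaging over $s$ and letting $T\to\infty$ gives $\ln|\langle0|\Psi\rangle|^2\ge-N\ge-2f$. Hence, for $\beta>2$,

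$$\frac{\ln Z_\beta}\beta\le f\le\frac{\ln Z_\beta}{\beta-2}.$$

Positivity of the coefficients and (1), taken at the coupling $2\alpha$, bound the truncation error:

$$0\le Z_\beta-Z^{(n)}\le\delta_n\equiv2^{-n}(e^Y-1),\qquad Y=\beta(2\alpha+4\gamma\alpha^2).$$

We therefore have $f_n^-\le f\le f_n^+$ with

$$f_n^-=\max\Big\{\frac{\ln Z^{(n)}}\beta,\ \gamma\alpha^2\Big\},\qquad f_n^+=\min\Big\{\frac{\ln(Z^{(n)}+\delta_n)}{\beta-2},\ \gamma\alpha^2+3\ln^2\alpha\Big\}, \tag{29}$$

where the last entry is used only for $\alpha\ge3$.

Take $n$ large and $\beta=\sqrt n/\ln n$. If $\alpha^2\le\sqrt n\ln n$, then $Y\le4\gamma n+o(n)$. Also $Y\le6\beta f$, so that $\delta_n\le6\beta fe^{-n/4}$. The first entries in (29) then differ by at most $(2f+\delta_n)/(\beta-2)$. For larger $\alpha$ we use the second entries, whose relative difference is $3\ln^2\alpha/\gamma\alpha^2$. Altogether,

$$\sup_{\alpha>0}\frac{f_n^+-f_n^-}f=O\Big(\frac{\ln n}{\sqrt n}\Big). \tag{30}$$

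The only strong-coupling input in this interpolation is the leading coefficient $\gamma$.

**7)** We now treat the mass. Send a unit current from $0$ to $\beta$ through the network of part 3, and write $R_\beta=R(0,\beta)$, so that $\langle R_\beta\rangle/\beta\to1/m$. Let $U$ be the voltage drop across an interval $(s,t)$ of length $\tau$ and resistance $R$. Reciprocity and the maximum principle give $|U|\le R\le\tau$. Integrating over the position of the interval, we have

$$\int U\,ds=\tau R_\beta+O(\tau^2). \tag{31}$$

The currents in the wire and in the springs passing any given time add up to one. Integration over that time gives $\beta-R_\beta=\sum_iu_i^2\tau_iU_i$. A newly added spring reduces its own voltage drop by the factor $1+u^2R$. Using (12) and $\int_0^\infty u^2(1+u^2R)^{-5/2}du=\frac13R^{-3/2}$, we find the exact relation

$$\beta-\langle R_\beta\rangle=\frac\alpha{3\sqrt\pi}\iint ds\,dt\;\tau e^{-\tau}\,\langle R^{-3/2}U\rangle. \tag{32}$$

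Now $R^{-3/2}U\le R^{-1/2}-\tau^{-3/2}(R-U)$. After division by $\beta$, the first term contributes $N/3$ in the limit. By (31), the average of $R-U$ tends to $r(\tau)-\tau/m$. Inserting (11), we obtain

$$d\le\frac N3-\frac\alpha3\int q(\lambda)\,\nu(d\lambda),\qquad q(\lambda)=\frac{1-(1+\lambda)^{-1/2}}\lambda.$$

The function $q$ is positive, decreasing and convex. Jensen's inequality therefore yields

$$d\,\Big\{1+\frac\alpha3\,q\Big(\frac{2\alpha y}{3d}\Big)\Big\}\le\frac N3, \tag{33}$$

which contains the left half of (6).

For the right half we use positive correlations of the springs. Such monotonicity arguments underlie the earlier lower bounds on the mass [11,15], and Polzer [15] obtained a bound linear in $\alpha$ for regular interactions.

The quantity $\alpha\,\partial_\alpha\langle R_\beta\rangle$ is the covariance of $R_\beta$ with the number of springs. By (12), it equals the covariance of $R_\beta$ with $\int\mu$, plus the mean change of $R_\beta$ on adding a spring with the weight $\mu$. Since $\mu$ increases when springs are added, the FKG inequality holds [16], first with a cutoff on $u$ and then in the limit. The first term is therefore nonpositive. The change of $R_\beta$ is $-u^2U^2/(1+u^2R)$, so that

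$$-\partial_\alpha\langle R_\beta\rangle\ge\frac1{3\sqrt\pi}\iint ds\,dt\,e^{-\tau}\tau^{-3/2}\langle U^2\rangle\ge\frac{\langle R_\beta\rangle^2}{6\beta}-O(1).$$

The last step uses (31) and the Schwarz inequality, and the error is uniform in $\alpha$. Integrating from $\alpha=0$ and letting $\beta\to\infty$ gives $m\ge1+\alpha/6$.

To extract numbers from (33) we need a lower bound on $f$. In Feynman's trial action [2], take the two frequencies to be $3$ and $3(1-\epsilon)$, and use $R^{-1/2}\ge\tau^{-1/2}+\frac12\tau^{-3/2}(\tau-R)$. This gives

$$f\ge\max_\epsilon\Big\{\alpha+\frac\alpha6(2\epsilon-\epsilon^2)-\frac94\epsilon^2\Big\}=\alpha+\delta,\qquad\delta=\frac{\alpha^2}{81+6\alpha}.$$

Equations (23) and (8) then imply

$$z^2\le(\alpha z-\delta)(w+\eta z),\qquad N\le\tfrac12\alpha+\tfrac32\alpha z-\delta. \tag{34}$$

A bound on $w$ now bounds $z$ and $N$. Through (33) it bounds $d$, and through (2) it returns a new bound on $w$. At $\alpha=3/2$, three passes give the following upper bounds on $(w,z,d)$:

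$$(0.1077,\ 0.191,\ 0.358),\qquad(0.0888,\ 0.152,\ 0.331),\qquad(0.0869,\ 0.148,\ 0.3285).$$

Hence

$$1.25\le m(3/2)<1.49. \tag{35}$$

Equations (36) and (37) of Ref. [1] give $m(3/2)=1.514$. That curve is thus excluded without any appeal to simulations.

The discrepancy is much larger if one accepts the value $N\approx1.89$ at $\alpha=3$, which follows from (8) and the five known energy coefficients [4] but is not rigorous. Equation (6) then gives $m(3)\lesssim2.7$, against the interpolated value $4.1$.

Three limitations remain. The closed bounds (3)-(5) are weakest in the crossover region, where they exceed the Monte Carlo value of $f$ by 37% at $\alpha=8$. The rate (30) is slow. Finally, the upper bound on the mass in (6) is empty once $N\ge3$, so it does not connect with the $\alpha^4$ law.

# TABLES

TABLE I. Bounds on $f=-E$. The lower bound is the better of Feynman's and Pekar's. The Monte Carlo values are those of [3], as tabulated in [4]. Our entries for $\alpha=1$ and $2$ use $d<0.22$ and $d<0.55$, obtained from one pass through (33) and (34). The last column is the better of the bounds of [6] and [8].

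| $\alpha$ | lower bound | Monte Carlo | upper bound (3)-(5) | earlier upper bound |
|---|---|---|---|---|
| 1 | 1.013 | 1.017 | 1.022 | 1.10 |
| 2 | 2.055 | 2.070 | 2.124 | 2.49 |
| 3 | 3.133 | 3.168 | 3.331 | 4.32 |
| 5 | 5.440 | 5.553 | 6.328 | 9.77 |
| 8 | 9.695 | 9.922 | 13.57 | 22.8 |
| 20 | 45.28 | | 62.03 | 120 |
| 100 | 1085 | | 1149 | 2600 |
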